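\documentclass[a4paper]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\kbar}{\overline{\mf k}}
\newcommand{\pair}[2]{\langle #1, #2^\vee\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\title{Ideals in enveloping algebras of Kac-Moody algebras of indefinite and affine type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be the Kac-Moody algebra of an indecomposable generalised Cartan matrix $A$, not necessarily symmetrisable.
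For affine $A$, Biswal and Sierra showed that the central quotients of $U(L)$ have just-infinite growth and are simple at nonzero level.
We extend their theorem to every $A$ of infinite type, by listing all two-sided ideals of $U(L)$ when $A$ is indefinite. We also sharpen it for primitive ideals when $A$ is affine. Our results include:

\noindent{\bf Theorem 1.} If $A$ is indefinite, then every nonzero ideal of a central quotient of $U(L)$ contains the image of $[L,L]$. If moreover $\det A \neq 0$, then the augmentation ideal is the only nontrivial ideal of $U(L)$.

\noindent{\bf Theorem 2.} If $A$ is affine or indefinite, then a simple $[L,L]$-module either has centrally generated annihilator or factors through a finite-dimensional Lie algebra.

We prove a Poisson version of Theorem 1, and show that the enveloping algebra of an arbitrary Kac-Moody algebra has the ascending chain condition on two-sided ideals exactly when there is no affine component.
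\end{abstract}

\maketitle

\section{Introduction}\label{INTRO}

Throughout, $\kk$ is an algebraically closed field of characteristic zero.
Let $A$ be an indecomposable generalised Cartan matrix of affine or indefinite type, and let $L$ be its Kac-Moody algebra over $\kk$, as defined in \cite[Chapter~1]{Kac}. We do not assume that $A$ is symmetrisable.
Biswal and Sierra \cite{BS} found that when $A$ is affine, the nonzero two-sided ideals of the central quotients of $U(L)$ are very large. We show that this is true for every $A$, and that in indefinite type the ideals are so few that they can be listed.

Write $L' = [L,L]$, and let $\mf k$ stand for either $L$ or $L'$. Both have the same centre $\mf c$, and $\dim \mf c = \dim L/L'$ is the corank of $A$.
Put $Z = U(\mf c) = S(\mf c)$. For $\lambda \in \mf c^*$, let $\mf z_\lambda$ be the ideal of $Z$ generated by the elements $c - \lambda(c)$ with $c \in \mf c$, and set
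\[ U_\lambda(\mf k) = U(\mf k)/\mf z_\lambda U(\mf k), \qquad S_\lambda(\mf k) = S(\mf k)/\mf z_\lambda S(\mf k). \]
An algebra has {\em just-infinite growth} if its Gelfand-Kirillov (GK) dimension is infinite, while that of its quotient by any nonzero ideal is finite. We prove:

\begin{theorem}\label{ithm:U}
Let $A$ be affine or indefinite, and let $\lambda \in \mf c^*$.
\begin{itemize}
\item[(0)] $U_\lambda(\mf k)$ has just-infinite growth.
\item[(1)] $U_\lambda(\mf k)$ is simple whenever $\lambda \neq 0$.
\item[(2)] If $\mf c \neq 0$, then each nonzero ideal of $U(\mf k)$ has nonzero intersection with $Z$.
\item[(3)] A primitive ideal of $U(L')$ either is generated by its intersection with $Z$, or contains a Lie ideal of finite codimension in $L'$.
\end{itemize}
\end{theorem}

For affine $A$, twisted or not, parts (0)--(2) are the main theorem of \cite{BS}, which we use and do not reprove. Our contributions are all four parts in indefinite type, and part (3) in affine type. Part (3) says that a proper primitive quotient of the enveloping algebra of a loop algebra, known from \cite{BS} to have polynomial growth, is a quotient of the enveloping algebra of a finite-dimensional Lie algebra. In particular it is noetherian.

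In indefinite type, Theorem~\ref{ithm:U} comes from a complete classification.

\begin{theorem}\label{ithm:class}
Let $A$ be indefinite. Put $U = U(\mf k)$ and $\mf m = L'U$.
\begin{itemize}
\item[(1)] For each ideal $J$ of $U$ there is a unique ideal $\mf a$ of $Z$ with $\mf a \mf m \subseteq J \subseteq \mf a U$.
\item[(2)] The ideals $J$ belonging to a given $\mf a$ are in bijection with the $S(\mf k/L')$-submodules of $\mf aU/\mf a\mf m \cong (\mf a/\mf c\mf a)\otimes S(\mf k/L')$.
\item[(3)] Every proper quotient of $U_0(L)$ is commutative, and the only nontrivial ideal of $U_0(L')$ is the augmentation ideal. If $\det A \neq 0$, then $U(L)$ has exactly three ideals.
\end{itemize}
\end{theorem}

There is a parallel statement for the Kostant-Kirillov Poisson structure on $S(\mf k)$. Its second sentence was proved for affine $A$ in \cite[Theorem~1.2]{BS}.

\begin{theorem}\label{ithm:S}
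If $A$ is indefinite and $I$ is a Poisson ideal of $S = S(\mf k)$, then there is a unique ideal $\mf a$ of $Z$ such that $\mf a (L'S)^n \subseteq I \subseteq \mf a S$ for some $n$.
Consequently, proper Poisson quotients of $S_\lambda(\mf k)$ have finite GK-dimension; $S_\lambda(\mf k)$ is Poisson simple for $\lambda \neq 0$; and if $\mf c \neq 0$, each nonzero Poisson ideal of $S$ has nonzero intersection with $Z$.
\end{theorem}

The classification determines the annihilator of every representation with a central character.

\begin{theorem}\label{ithm:ann}
Let $A$ be indefinite, and let $N$ be a representation of $L$ on which $\mf c$ acts by $\lambda \in \mf c^*$. If $L'N \neq 0$, then $\ann_{U(L)} N = \mf z_\lambda U(L)$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{ithm:class}(1) to the annihilator. The ideal $\mf a$ contains the maximal ideal $\mf z_\lambda$, and $\mf a \neq Z$ because $L'N \neq 0$.
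\end{proof}

For example, every nontrivial representation of $E_{10}$ is faithful over $U(E_{10})$. For Verma modules over symmetrisable algebras, Theorem~\ref{ithm:ann} is due to Chari \cite{Chari}; this is the closest earlier result in indefinite type that we know of.

Just-infinite growth was established for central quotients of the Virasoro enveloping algebra by Iyudu and Sierra \cite{IS}, and Pham and Tan \cite{PT} have recently proved that the nonzero central quotients are simple.
For an untwisted loop algebra $\mc L$, Petukhov and Sierra \cite{PS} strengthened \cite{BS} by showing that every nonzero ideal of $U(\mc L)$ contains the common annihilator of all $n$-fold tensor products of evaluation modules, for some $n$. They also reduced the description of the Poisson primitive ideals of $S(\mc L)$ to finite-dimensional Lie algebras. The affine case of Theorem~\ref{ithm:U}(3) is the noncommutative counterpart of that reduction.
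Enveloping algebras with only one nontrivial ideal were found earlier, among those of locally simple Lie algebras, by Penkov and Petukhov \cite{PP}.

We take from \cite{BS} the plan of using the adjoint action to replace an element of an ideal by a polynomial in well-placed root vectors, and then shortening that polynomial. Their way of doing this depends on the loop realisation and on counting monomials, and neither is available in indefinite type.
Instead, we move the finite-dimensional space spanned by the variables of the polynomial, by taking limits along real root subgroups. We arrive at a position in which some element of $L'$ acts on the polynomial as $e_\gamma\, \partial/\partial e_\alpha$, for real roots $\alpha$ and $\gamma$. After saturating the ideal, the factor $e_\gamma$ can be cancelled. Hyperbolic dihedral subgroups of the Weyl group do the work of an invariant form, which is why symmetrisability is not needed.

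It was asked in \cite{BS} whether enveloping algebras of affine algebras satisfy the ascending chain condition (ACC) on two-sided ideals, and \cite{PS} gave a negative answer for untwisted loop algebras. Their counterexample and our classification together settle the question for all Kac-Moody algebras.

\begin{proposition}\label{iprop:ACC}
Let $A$ be any generalised Cartan matrix, possibly decomposable. Then $U(\mf k)$ has ACC on two-sided ideals if and only if no component of $A$ is affine.
\end{proposition}

We do not attempt to list all ideals at level zero in affine type.

\smallskip

The paper is organised as follows. Section~\ref{BASICS} contains the facts about roots that we need, and Section~\ref{REDUCTION} proves the reduction result on which the indefinite case rests. Section~\ref{INDEF} deduces all of our theorems in indefinite type. Section~\ref{AFFINE}, which is independent of Sections~\ref{REDUCTION} and \ref{INDEF}, proves Theorem~\ref{ithm:U}(3) in affine type. Section~\ref{ACC} proves Proposition~\ref{iprop:ACC}.

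\section{Roots and basic facts}\label{BASICS}

We first fix notation and collect standard properties of $L$. We then construct sequences of real roots whose root vectors eventually commute with prescribed root spaces.

\subsection{Basic facts about $L$}
Let $A = (a_{ij})$ have size $\ell$. Write $L = \mf n_- \oplus \mf h \oplus \mf n_+$, with Chevalley generators $e_i, f_i$, simple roots $\alpha_i$ and simple coroots $\alpha_i^\vee$, so that $\pair{\alpha_j}{\alpha_i} = a_{ij}$. Let $Q$ be the root lattice, $Q_\RR = Q \otimes_\ZZ \RR$, $\Delta \subset Q$ the set of roots, and $W$ the Weyl group. The algebra $L = \bigoplus_{\nu \in Q} L_\nu$ is $Q$-graded. The height $\height$ is the linear function on $Q_\RR$ with value $1$ on each $\alpha_i$.

The following facts hold without symmetrisability. The proofs cited from \cite{Kac} are valid over $\kk$.

\begin{itemize}
\item[(F1)] We have $\mf c = \{h \in \mf h : \alpha_i(h) = 0 \text{ for all } i\} \subseteq L'$. No nonzero element of $\mf n_+$ commutes with all the $f_i$, and no nonzero element of $\mf n_-$ commutes with all the $e_i$ \cite[\S\S1.5, 1.6]{Kac}.

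\item[(F2)] A real root $\gamma$ has a coroot $\gamma^\vee$, of the same sign, and a reflection $s_\gamma \in W$. The space $L_\gamma = \kk e_\gamma$ is a line, and we scale so that $[e_\gamma, e_{-\gamma}] = \gamma^\vee$. The resulting copy of $\mf{sl}_2$ acts locally finitely on $L$. Each $w \in W$ lifts to an automorphism $\widetilde w$ of $L$ with $\widetilde w L_\nu = L_{w\nu}$, which is a product of operators $\exp(\pm\ad e_i)$ and $\exp(\pm \ad f_i)$ \cite[\S\S3.6, 3.8, 5.1]{Kac}. Thus $\widetilde w$ preserves ideals of $U(\mf k)$ and Poisson ideals of $S(\mf k)$.

\item[(F3)] An element of $W$ changes the sign of only finitely many roots, and these are real \cite[\S\S3.7, 5.2]{Kac}.

\item[(F4)] For real roots $\beta,\gamma$, the integers $\pair{\beta}{\gamma}$ and $\pair{\gamma}{\beta}$ are both positive, both negative, or both zero.
To see this, we may assume $\gamma = \alpha_i$ and $0 < \beta \neq \alpha_i$. The root $s_\beta \alpha_i$ is negative exactly when $\pair{\alpha_i}{\beta} > 0$, and its coroot $s_\beta\alpha_i^\vee$ is negative exactly when $\pair{\beta}{\alpha_i} > 0$. Replacing $\beta$ by $s_{\alpha_i}\beta$ deals with negative values.

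\item[(F5)] Since $A$ is indecomposable, a $W$-stable subspace of $Q_\RR$ that contains a real root contains every simple root, and likewise for coroots. For the same reason, the only Lie ideal of $L'$ containing $e_1$ is $L'$.

\item[(F6)] Suppose $A$ is indefinite. There is $u \in Q_\RR$ with $\pair{u}{\alpha_i} < 0$ for all $i$. Each positive root pairs negatively with some simple coroot, and each positive coroot pairs negatively with some simple root \cite[Theorem~4.3]{Kac}. In particular no root lies in
\[ Q_0 := \{\nu \in Q : \pair{\nu}{\alpha_i} = 0 \text{ for all } i\}.\]
\end{itemize}

{\em From here to the end of Section~\ref{INDEF}, the matrix $A$ is indefinite.}

\begin{lemma}\label{lem:unbounded}
For each real root $\beta$, the integers $\pair{\beta}{\gamma}$ with $\gamma \in W\alpha_1$ are unbounded above and below.
\end{lemma}
\begin{proof}
By (F6), any positive coroot is raised by some simple reflection. So $W\alpha_1^\vee$ contains positive coroots of arbitrarily large height, and $u$ is unbounded on $W\alpha_1^\vee$. The elements of $Q_\RR$ that are bounded on $W\alpha_1^\vee$ therefore form a proper $W$-stable subspace. By (F5) it does not contain $\beta$. Finally, $W\alpha_1 = -W\alpha_1$.
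\end{proof}

\subsection{Axes}
Call a pair $(\gamma,\delta)$ of real roots {\em hyperbolic} if $\pair{\gamma}{\delta}\pair{\delta}{\gamma} > 4$. By (F4), it is enough that $|\pair{\gamma}{\delta}| \geq 5$. By Lemma~\ref{lem:unbounded}, every real root belongs to a hyperbolic pair.

Given such a pair, there is a decomposition $Q_\RR = \Pi \oplus \Pi^0$, defined over $\mathbb Q$, where $\Pi = \RR\gamma + \RR\delta$ and $\Pi^0$ is the common kernel of $\gamma^\vee$ and $\delta^\vee$. The element $w = s_\gamma s_\delta$ fixes $\Pi^0$ pointwise. On $\Pi$ it has determinant $1$ and trace $\pair{\gamma}{\delta}\pair{\delta}{\gamma} - 2 \geq 3$, so its eigenvalues are irrational numbers $\tau > 1$ and $\tau^{-1}$. In particular, neither eigenline contains a nonzero rational vector. Write $\gamma = \gamma^+ + \gamma^-$ with $w\gamma^\pm = \tau^{\pm 1}\gamma^\pm$, and put
\[ \gamma_n = w^n\gamma = \tau^n\gamma^+ + \tau^{-n}\gamma^- \qquad (n \in \ZZ).\]
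Each reflection in the group $\langle s_\gamma, s_\delta\rangle$ conjugates $w$ to $w^{-1}$, and so interchanges the eigenlines. Hence $s_\gamma\gamma^\pm = -\gamma^\mp$ and $s_\gamma\gamma_n = -\gamma_{-n}$.

The kernel of $\height$ on $\Pi$ is a rational line, so $\height\gamma^\pm \neq 0$. If these two heights had the same sign, then $s_\gamma$ would change the sign of every $\gamma_n$, contrary to (F3). Replacing $w$ by $w^{-1}$ if necessary, we always arrange that
\[ \height\gamma^+ > 0 > \height\gamma^-.\]
Thus $\height \gamma_n \to \infty$ as $n \to \infty$. Define linear functions $a, b$ on $Q_\RR$ by
\[ \nu \in a(\nu)\gamma^+ + b(\nu)\gamma^- + \Pi^0.\]
We call the data $(a, b, (\gamma_n))$ an {\em axis based at $\gamma$}. Note that $a(\gamma) = b(\gamma) = 1$.

Let $\beta = x\gamma^+ + y\gamma^-$ be $\delta$ or one of the $\gamma_n$. Then $xy \neq 0$, and $s_\beta$ interchanges $x\gamma^+$ with $-y\gamma^-$. Therefore
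\begin{equation}\label{eq:coroot}
\pair{\nu}{\beta} = \frac{a(\nu)}{x} + \frac{b(\nu)}{y}, \qquad b(s_\beta\nu) = -\frac{y}{x}\,a(\nu).
\end{equation}

\begin{lemma}\label{lem:axis}
Fix an axis and let $\nu \in Q$.
\begin{itemize}
\item[(1)] $a(\nu) = 0 \iff b(\nu) = 0 \iff \nu \in \Pi^0$.
\item[(2)] $\pair{\nu}{\gamma_n} = \tau^{-n}a(\nu) + \tau^n b(\nu)$ and $b(s_{\gamma_n}\nu) = -\tau^{-2n}a(\nu)$.
\item[(3)] If $\nu$ is a negative imaginary root, then $b(\nu) \geq 0$.
\item[(4)] If $b(\nu) > 0$, then $L_{\nu+\gamma_n} = 0$ for $n \gg 0$. If $b(\nu) < 0$, then $L_{\nu - \gamma_n} = 0$ for $n \gg 0$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (1) holds because the projection of $\nu$ to $\Pi$ is rational, and (2) is a case of \eqref{eq:coroot}.

If $b(\nu) \neq 0$, then $\height(w^j\nu)$ has the sign of $a(\nu)$ for $j \gg 0$, and the sign of $-b(\nu)$ for $j \ll 0$. With (F3), this gives (3). It also shows that if $\mu$ is a root with $a(\mu)b(\mu) > 0$, then some $w^j\mu$ is one of the finitely many roots whose sign is changed by $w$. The function $ab$ is $w$-invariant, so it is bounded above on $\Delta \cup \{0\}$. If $b(\nu) > 0$, its value at $\nu + \gamma_n$ is $(a(\nu)+\tau^n)(b(\nu)+\tau^{-n})$, which tends to $+\infty$. This proves the first half of (4). The second half follows because $\Delta = -\Delta$.
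\end{proof}

The next two lemmata say that an axis can be put in general position, and that its base can be changed.

\begin{lemma}\label{lem:generic}
Let $\gamma$ be a real root and let $X \subset Q \setminus Q_0$ be finite. There is an axis based at $\gamma$ for which $b$ vanishes nowhere on $X$.
\end{lemma}
\begin{proof}
We claim that for each finite nonempty $X \subset Q\setminus Q_0$ there is a real root $\delta$ with $|\pair{\nu}{\delta}| \geq 5$ for all $\nu \in X$. Applied to $X \cup \{\gamma\}$, this gives a hyperbolic pair $(\gamma,\delta)$ whose axis is as required, by Lemma~\ref{lem:axis}(1).

By Lemma~\ref{lem:axis}(1,2), the claim holds for $X$ as soon as some hyperbolic pair has $\Pi^0 \cap X = \emptyset$. Suppose first that $X = \{\nu,\nu'\}$, possibly with $\nu = \nu'$. Let $Y$ be the span of the coroots $\beta^\vee$ of real roots with $\pair{\nu}{\beta} \neq 0$. For each $i$, either $\alpha_i^\vee \in Y$ or $s_{\alpha_i}\nu = \nu$, and in both cases $s_{\alpha_i}$ preserves $Y$. As $Y$ contains a simple coroot, it contains all of them by (F5). So $\nu'$ does not vanish on $Y$, and there is a real root $\beta$ with $\pair{\nu}{\beta}\pair{\nu'}{\beta} \neq 0$. Any hyperbolic pair containing $\beta$ will do.

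If $|X| > 2$, pick $\nu \in X$. By induction, let $\delta$ satisfy the claim for $X \setminus\{\nu\}$, and let $\beta$ satisfy it for $\{\nu,\delta\}$. Then $(\delta,\beta)$ is hyperbolic and has $\Pi^0 \cap X = \emptyset$.
\end{proof}

\begin{lemma}\label{lem:rebase}
Fix an axis, a finite set $X \subset Q$ on which $b$ vanishes nowhere, and a real root $\beta$ with $b(\beta) > 0$. There is an axis $(a', b', (\beta_n))$ based at $\beta$ such that $b'(\nu)$ and $b(\nu)$ have the same sign for every $\nu \in X$.
\end{lemma}
\begin{proof}
Take $n \gg 0$. Then $p = \pair{\beta}{\gamma_n} \geq 5$ by Lemma~\ref{lem:axis}(2), and $q = \pair{\gamma_n}{\beta} \geq 1$ by (F4). We use the axis of the pair $(\beta,\gamma_n)$. Write $\gamma_n = x\beta^+ + y\beta^-$. By \eqref{eq:coroot}, $x + y = q$ and $1/x + 1/y = p$. So $x$ and $y$ are positive, $\min(x,y) \leq 1$, and $\max(x,y) \geq 1/2$.

If $x \leq y$, then $\gamma_n - x\beta = (y-x)\beta^-$ has height at most $0$, and so $\height\gamma_n \leq |\height\beta|$. This is false for large $n$. Hence $x > y$ and $x \geq 1/2$. By \eqref{eq:coroot} again,
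\[ \Bigl(\frac1y - \frac1x\Bigr) b'(\nu) = \pair{\nu}{\gamma_n} - \frac{\pair{\nu}{\beta}}{x}.\]
For $\nu \in X$, the last term is bounded independently of $n$, while $\pair{\nu}{\gamma_n}$ tends to infinity with the sign of $b(\nu)$.
\end{proof}

\section{A reduction result for symmetric algebras in indefinite type}\label{REDUCTION}

This section studies subrepresentations of $S(\mf k)$ under the adjoint action. To treat all ideals of $Z$ at once, we allow coefficients in an arbitrary $Z$-module $C$. Put
\[ P = C \otimes_Z S(\mf k), \qquad \kbar = \mf k/\mf c.\]
The adjoint action on $S(\mf k)$ is $Z$-linear, so $L'$ acts on $P$. The space $\kbar$ is $Q$-graded, and we identify its nonzero weight spaces with those of $L$.

For a subspace $V \subseteq \kbar$ with preimage $\widetilde V \subseteq \mf k$, let $P(V) = C \otimes_Z S(\widetilde V) \subseteq P$. If $v_1,\dots,v_m \in \mf k$ lift a basis of $V$, then each element of $P(V)$ is uniquely a polynomial in the $v_j$ with coefficients in $C$. In particular $P(0) = C$. The goal of the section is:

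\begin{proposition}\label{prop:reduction}
Let $M$ be a nonzero $L'$-subrepresentation of $P$ with $M \cap C = 0$. There are a root $\gamma \in W\alpha_1$, a subspace $V \subseteq \kbar$ with $[e_\gamma, \widetilde V] = 0$, and an element $G \in P(V)$, such that
\[ e_\gamma G \in M \quad\text{and}\quad G \notin M.\]
\end{proposition}

Fix such an $M$ for the rest of the section. Call a finite-dimensional subspace $V \subset \kbar$ {\em dependent} if $M \cap P(V) \neq 0$. Graded dependent subspaces exist, and the zero subspace is not dependent. Let $\mc D$ be the set of those $Q$-graded dependent subspaces whose dimension is least. The {\em weights} of a graded subspace $V$ are the $\nu \in Q$ with $V_\nu \neq 0$.

\subsection{Moving dependent subspaces}
Let $\beta$ be a real root. The {\em initial term} of a nonzero $v \in \kbar$ is its nonzero component of largest $\ad\beta^\vee$-eigenvalue. For a finite-dimensional graded $V \subset \kbar$, let $V^\beta$ be the span of the initial terms of elements of $\exp(\ad e_\beta)V$. This is the limit of $\exp(t \ad e_\beta)V$ as $t \to \infty$, formed as in the theory of Gr\"obner degenerations.

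We have $\dim V^\beta = \dim V$. The construction can be carried out separately on each coset of $\ZZ\beta$ in $Q$, and $\beta^\vee$ separates the elements of a coset. So $V^\beta$ is again graded.

\begin{lemma}\label{lem:limit}
If $V \in \mc D$, then $V^\beta \in \mc D$.
\end{lemma}
\begin{proof}
As $M$ is stable under $\exp(\ad e_\beta)$, the space $V' = \exp(\ad e_\beta)V$ is dependent. Choose a basis $v_1,\dots,v_m$ of $V'$ whose initial terms $u_1,\dots,u_m$ are a basis of $V^\beta$. Lift these vectors to $\mf k$ by a graded linear section. There is a nonzero polynomial $p$, with coefficients in $C$, such that $F = p(v_1,\dots,v_m) \in M$.

Assign to the $j$th variable the $\ad\beta^\vee$-eigenvalue of $u_j$ as its degree, and let $p_0$ be the part of $p$ of top degree. Then $p_0(u_1,\dots,u_m)$ is a nonzero element of $P(V^\beta)$. It is a component of $F$ in the eigenspace decomposition of $\ad \beta^\vee$, so it lies in $M$.
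\end{proof}

Passing from $V$ to $V^\beta$ moves weights in the direction of $\beta$. To measure this, for a function $\varphi: Q \to \ZZ$ put $\varphi(V) = \sum_\nu \varphi(\nu)\dim V_\nu$.

\begin{lemma}\label{lem:monotone}
Suppose that $\varphi(\mu+\beta) \leq \varphi(\mu)$ for all $\mu \in Q$. If there is $\nu$ with $\varphi(\nu+\beta) < \varphi(\nu)$ and $[e_\beta, V_\nu] \not\subseteq V$, then $\varphi(V^\beta) < \varphi(V)$.
\end{lemma}
\begin{proof}
For $\mu \in Q$ let $E_\mu = \bigoplus_{j \geq 0}\kbar_{\mu - j\beta}$, and put
\[ d_\mu = \dim (V \cap E_\mu) - \dim (V^\beta \cap E_\mu), \qquad K_\mu = \{u \in V : \exp(\ad e_\beta)u \in E_\mu\}.\]
Almost all $d_\mu$ vanish. The elements of $K_\mu$ have all their components in $\mu + \ZZ\beta$, and $\dim K_\mu = \dim(V^\beta \cap E_\mu)$. The graded projection $K_\mu \to V \cap E_\mu$ is injective, because $u$ and $\exp(\ad e_\beta)u$ have the same lowest component. Thus $d_\mu \geq 0$.

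If $d_\nu = 0$, then each $v \in V_\nu$ is the projection of some $u = v + u_{\nu+\beta} + u_{\nu+2\beta} + \cdots$ in $K_\nu$. The component of $\exp(\ad e_\beta)u$ of weight $\nu+\beta$ vanishes, so $[e_\beta, v] = -u_{\nu+\beta} \in V$. This contradicts the hypothesis, so $d_\nu > 0$.

Finally, $\dim V_\mu - \dim (V^\beta)_\mu = d_\mu - d_{\mu-\beta}$. Summation by parts gives
\[ \varphi(V) - \varphi(V^\beta) = \sum_\mu d_\mu\bigl(\varphi(\mu) - \varphi(\mu+\beta)\bigr) > 0. \qedhere\]
\end{proof}

We now improve the position of $V$ in two stages. The first removes the positive imaginary weights and the zero weight.

\begin{lemma}\label{lem:negative}
Some $V \in \mc D$ is contained in $\mf n_-$ and contains one of the $f_i$.
\end{lemma}
\begin{proof}
Let $\varphi(\nu) = \max(0, 1+\height\nu)$, and choose $V \in \mc D$ with $\varphi(V)$ least. By Lemmata~\ref{lem:limit} and \ref{lem:monotone},
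\begin{equation}\label{eq:stable}
[e_\beta, V_\nu] \subseteq V \quad\text{whenever $\beta$ is a negative real root and $\height\nu \geq 0$.}
\end{equation}
Suppose that $V \not\subseteq \mf n_-$, and let $v \in V$ be a nonzero homogeneous vector of least non-negative height. If this height were positive, then some $[f_i, v]$ would be nonzero in $\kbar$, by (F1) and the fact that $\alpha_i^\vee \notin \mf c$. By \eqref{eq:stable} this contradicts the choice of $v$. So $v \in \mf h/\mf c$, and $\alpha_i(v) \neq 0$ for some $i$.

Take an axis based at $\alpha_i$. Any two of the $\gamma_n$ span a rational plane containing $\alpha_i$, so at most one of them vanishes on $v$. Then \eqref{eq:stable} gives $e_{-\gamma_n} \in V$ for all $n \gg 0$, which is impossible as $\dim V < \infty$. Hence $V \subseteq \mf n_-$.

Now let $\varphi = -\height$, and choose $V$ with $\varphi(V)$ least among the members of $\mc D$ contained in $\mf n_-$. Suppose $V$ contains no $f_i$. For each $i$, every weight of $V$ has a negative coefficient at some simple root other than $\alpha_i$, so $V^{\alpha_i} \subseteq \mf n_-$. Lemma~\ref{lem:monotone} gives $[e_i, V] \subseteq V$. A nonzero homogeneous vector of greatest height in $V$ has height at most $-2$, and so it commutes with every $e_i$ in $L$. This contradicts (F1).
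\end{proof}

The second stage reflects some real weights, so that all the weights lie on one side of a hyperplane and the nearest is real.

\begin{lemma}\label{lem:fold}
There are $V \in \mc D$, an axis, and a weight $\alpha$ of $V$ which is a real root, such that for every weight $\nu$ of $V$:
\begin{itemize}
\item[(1)] $b(\nu) > 0$;
\item[(2)] either $b(\nu-\alpha) > 0$ or $\nu - \alpha \in Q_0$.
\end{itemize}
\end{lemma}
\begin{proof}
For $V \in \mc D$, let $X(V)$ consist of the weights of $V$ and those differences of two weights which do not lie in $Q_0$. Call a pair consisting of $V$ and an axis {\em admissible} if each weight of $V$ is a real root or a negative imaginary root, and $b$ vanishes nowhere on $X(V)$. The {\em defect} of an admissible pair is the number of weights $\nu$ with $b(\nu) < 0$. Such weights are real, by Lemma~\ref{lem:axis}(3).

An admissible pair of positive defect exists. Indeed, take $V \ni f_i$ from Lemma~\ref{lem:negative}. Then $X(V) \cap Q_0 = \emptyset$ by (F6), so Lemma~\ref{lem:generic} gives a suitable axis based at $\alpha_i$, and $b(-\alpha_i) = -1$.

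Choose an admissible pair whose defect is positive and as small as possible. Let $\mu$ be a weight with $b(\mu) < 0$. By Lemma~\ref{lem:rebase}, we may assume that the axis is based at $-\mu$, without affecting admissibility or the defect. Thus $a(\mu) = -1$.

Let $n \gg 0$, and put $s = s_{\gamma_n}$ and $V_1 = V^{\gamma_n} \in \mc D$. Distinct weights of $V$ lie in distinct cosets of $\ZZ\gamma_n$, so we can compute $V_1$ one weight at a time, using Lemma~\ref{lem:axis}(4).
\begin{itemize}
\item If $b(\nu) > 0$, then $e_{\gamma_n}$ commutes with $V_\nu$, and $V_\nu$ is unchanged.
\item If $b(\nu) < 0$, then $e_{-\gamma_n}$ commutes with $V_\nu = L_\nu$. So $e_\nu$ is a lowest weight vector for the $\mf{sl}_2$ of $\gamma_n$, and $V_\nu$ is replaced by $L_{s\nu}$.
\end{itemize}

The reflected weights $s\nu$ are real. By Lemma~\ref{lem:axis}(1,2), the numbers $b(s\nu) = -\tau^{-2n}a(\nu)$ are nonzero, and for large $n$ they are smaller in absolute value than the value of $b$ at any unchanged weight. If two reflected weights have $s\nu - s\nu' \notin Q_0$, then $\nu - \nu' \in X(V)$, and so $b(s\nu - s\nu') = -\tau^{-2n}a(\nu-\nu') \neq 0$. Therefore $V_1$, with the same axis, is admissible.

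Since $b(s\mu) > 0$, the defect has dropped, and by minimality it is now zero. This is (1) for $V_1$. The minimum of $b$ on the weights of $V_1$ is attained at a reflected weight $\alpha$, which is real. Admissibility then gives (2).
\end{proof}

\subsection{Removing one letter}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Take $V$, $\alpha$ and an axis from Lemma~\ref{lem:fold}. Zero is not a weight of $V$, so we may regard $V$ as a subspace of $L'$, with $\widetilde V = V \oplus \mf c$. The set $W\alpha_1 = -W\alpha_1$ spans $Q_\RR$ by (F5), so it contains a root on which $b$ is positive. By Lemma~\ref{lem:rebase}, we may assume that the axis is based at this root.

Let $\gamma = \gamma_n$ with $n \gg 0$, so that $\gamma \in W\alpha_1$. For each weight $\nu$ of $V$, we have $[e_\gamma, L_\nu] = 0$ by Lemma~\ref{lem:axis}(4). If $\nu \neq \alpha$, then also $[e_\gamma, L_{\nu-\alpha}] = 0$: either the same lemma applies, or $\nu - \alpha \in Q_0\setminus\{0\}$ and $L_{\nu-\alpha} = 0$ by (F6). Moreover $\pair{\alpha}{\gamma} > 0$, so $\pair{\gamma}{\alpha} > 0$ by (F4).

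Put $x = [e_\gamma, e_{-\alpha}]$. For $v \in V$ we have $[x, v] = [e_\gamma,[e_{-\alpha}, v]]$. Hence
\[ [x, V_\nu] = 0 \quad (\nu \neq \alpha), \qquad [x, e_\alpha] = [e_\gamma, -\alpha^\vee] = \pair{\gamma}{\alpha}\, e_\gamma.\]
Writing elements of $P(V)$ as polynomials in a homogeneous basis of $V$ containing $e_\alpha$, we obtain
\[ x \cdot F = \pair{\gamma}{\alpha}\, e_\gamma \frac{\partial F}{\partial e_\alpha} \qquad\text{for all } F \in P(V).\]

Choose a nonzero $F \in M \cap P(V)$ of least degree in $e_\alpha$. This degree is positive, since otherwise $\bigoplus_{\nu\neq\alpha}V_\nu$ would be a smaller graded dependent subspace. So $G = \partial F/\partial e_\alpha$ is nonzero and has smaller degree in $e_\alpha$, whence $G \notin M$. On the other hand, $e_\gamma G$ is a scalar multiple of $x \cdot F \in M$.
\end{proof}

\section{Ideals in indefinite type}\label{INDEF}

We now prove the indefinite case of the theorems in the introduction. Write $U = U(\mf k)$, $S = S(\mf k)$ and $\mf m = L'U$. By the PBW theorem, $U$ is a free $Z$-module with a basis containing $1$ and $e_1$. We begin with ideals modulo which $e_1$ is nilpotent.

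\begin{lemma}\label{lem:nilpotent}
\begin{itemize}
\item[(1)] An ideal of $U$ containing a power of $e_1$ contains $L'$.
\item[(2)] A Poisson ideal of $S$ containing a power of $e_1$ contains a power of $L'S$.
\end{itemize}
\end{lemma}
\begin{proof}
(1). Let $e_1^q \in J$. By Lemma~\ref{lem:unbounded}, there is $\gamma \in W\alpha_1$ with $p = -\pair{\alpha_1}{\gamma} \geq 2q$. By (F2), $e_\gamma^q \in J$, and so
\[ (\ad e_\gamma)^p e_1 = \sum_{j=0}^p (-1)^j\binom pj e_\gamma^{p-j}e_1e_\gamma^j \in J.\]
By the representation theory of $\mf{sl}_2$, this is a nonzero element of $L_{s_\gamma\alpha_1}$. Thus $e_1 \in J$ by (F2), and $L' \subseteq J$ by (F5).

(2). We use a standard fact from differential algebra: if a derivation $D$ preserves an ideal $I$ of $S$ and $y^q \in I$, then $(Dy)^{2q-1} \in I$. Indeed, $y^{q-j}(Dy)^{2j-1} \in I$ for $1 \leq j \leq q$; to pass from $j$ to $j+1$, apply $D$ and multiply by $Dy$.

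Let $I$ be a Poisson ideal containing a power of $e_1$. By this fact $\sqrt I \cap L'$ is a Lie ideal, so it equals $L'$ by (F5). Choose $q \geq 1$ with $e_i^q, f_i^q \in I$ for all $i$. Every element of $[L', e_i]$ or $[L', f_i]$ then has its $(2q-1)$st power in $I$. These $2\ell$ subspaces span $L'$, since they contain the generators and all iterated brackets of the generators. So $y^n \in I$ for all $y \in L'$, where $n = 2\ell(2q-1)$. The powers $y^n$ span $S^n(L')$.
\end{proof}

We prove Theorem~\ref{ithm:class}(1) with coefficients in an arbitrary algebra $R$. This will be used for decomposable matrices in Section~\ref{ACC}. The saturation in the proof is the familiar one from Ore localisation at a locally ad-nilpotent element.

\begin{theorem}\label{thm:sandwich}
Let $R$ be a $\kk$-algebra and $J$ an ideal of $R \otimes U$. There is a unique ideal $\mf a$ of $R \otimes Z$ with $\mf a\mf m \subseteq J \subseteq \mf aU$, namely $\mf a = \{z \in R\otimes Z : ze_1 \in J\}$.
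\end{theorem}
\begin{proof}
Let
\[ T = \{u \in R\otimes U : e_1^q u \in J \text{ for some } q\}.\]
This is a right ideal containing $J$. For $y \in R \otimes U$ we have $e_1^n y = \sum_j \binom nj (\ad e_1)^j(y)\,e_1^{n-j}$, and $(\ad e_1)^j(y) = 0$ for large $j$. So $T$ is also a left ideal. In particular $T$ is stable under the automorphisms $\widetilde w$ of (F2). Since $e_1u \in T$ implies $u \in T$, it follows that
\begin{equation}\label{eq:cancel}
e_\gamma u \in T \implies u \in T \qquad\text{for all } \gamma \in W\alpha_1.
\end{equation}

Put $\mf a = T \cap (R \otimes Z)$ and $C = (R\otimes Z)/\mf a$. We claim that $T = \mf aU$. The symmetrisation map $\omega: S \to U$ is an isomorphism of $L'$-modules. It satisfies $\omega(yG) = y\,\omega(G)$ whenever $G$ is a polynomial in elements of $\mf k$ that commute with $y \in \mf k$. In particular $\omega$ is $Z$-linear, and induces an isomorphism
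\[ P = C\otimes_Z S \longrightarrow C \otimes_Z U = (R\otimes U)/\mf aU.\]
Let $M \subseteq P$ correspond to $T/\mf aU$. It is an $L'$-subrepresentation, and $M \cap C = 0$ by the definition of $\mf a$. If $M \neq 0$, take $\gamma$ and $G$ from Proposition~\ref{prop:reduction}, and let $u \in R\otimes U$ represent the image of $G$. As $e_\gamma$ commutes with $\widetilde V$, the image of $e_\gamma G$ is represented by $e_\gamma u$. So $e_\gamma u \in T$ and $u \notin T$, contradicting \eqref{eq:cancel}. This proves the claim, and shows that $J \subseteq \mf aU$.

Each $z \in \mf a$ commutes with $U$, so $\{u \in U : zu \in J\}$ is an ideal of $U$. It contains a power of $e_1$, and so contains $L'$ by Lemma~\ref{lem:nilpotent}(1). Thus $\mf a\mf m \subseteq J$.

Finally, for any ideal $\mf a$ of $R \otimes Z$ and $z \in R \otimes Z$, the PBW theorem shows that $ze_1 \in \mf aU$ only if $z \in \mf a$. So the two inclusions force the stated formula for $\mf a$.
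\end{proof}

Since $U$ is free over $Z$, and $U/\mf m = S(\mf k/L')$ is killed by $\mf c$, we have
\begin{equation}\label{eq:layer}
\mf aU/\mf a\mf m \cong \mf a\otimes_Z (U/\mf m) \cong (\mf a/\mf c\mf a)\otimes S(\mf k/L').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ithm:class}, and of Theorem~\ref{ithm:U}(0)--(2) in indefinite type]
Theorem~\ref{ithm:class}(1) is the case $R = \kk$ of Theorem~\ref{thm:sandwich}. The left and right actions of $U$ on \eqref{eq:layer} agree and factor through $S(\mf k/L')$, which gives Theorem~\ref{ithm:class}(2).

Let $J$ be an ideal strictly containing $\mf z_\lambda U$. Then $\mf a$ strictly contains $\mf z_\lambda$, so $\mf a = Z$ and $J \supseteq \mf m$. Hence $U/J$ is a quotient of the polynomial ring $S(\mf k/L')$. If $\det A \neq 0$, then $\mf c = 0$ and $L = L'$. This proves Theorem~\ref{ithm:class}(3). It also proves Theorem~\ref{ithm:U}(0), because $U_\lambda(\mf k)$ contains $U(\mf n_+)$, which has infinite GK-dimension.

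If $\lambda \neq 0$, then $J \supseteq \mf c + \mf z_\lambda \ni 1$, giving Theorem~\ref{ithm:U}(1). Lastly, any nonzero ideal has $\mf a \neq 0$ and contains $\mf a\mf c$, which is nonzero when $\mf c$ is. This is Theorem~\ref{ithm:U}(2).
\end{proof}

The next result includes the indefinite case of Theorem~\ref{ithm:U}(3).

\begin{corollary}\label{cor:primes}
The prime ideals of $U$ are the ideals $\mf pU$, for $\mf p$ a prime of $Z$, and the preimages of the primes of $S(\mf k/L')$. All of them are completely prime.
\end{corollary}
\begin{proof}
If $J$ is prime, then $(\mf aU)\mf m \subseteq J \subseteq \mf aU$ forces $J = \mf aU$ or $J \supseteq \mf m$. In the first case $\mf a = J \cap Z$ is prime. Conversely, $U/\mf pU$ has a filtration whose associated graded ring is the domain $(Z/\mf p)\otimes S(\kbar)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:S}]
Let $T = \{u \in S : e_1^qu \in I \text{ for some } q\}$. This is a Poisson ideal, because
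\[ e_1^{q+1}\{y,u\} = e_1\{y, e_1^qu\} - q\{y,e_1\}e_1^qu.\]
So \eqref{eq:cancel} holds as before. Put $\mf a = T \cap Z$. Proposition~\ref{prop:reduction}, with $C = Z/\mf a$ and $M = T/\mf aS$, shows that $T = \mf aS$. As $\mf a$ is finitely generated, the Poisson ideal $\{u \in S : \mf au \subseteq I\}$ contains a power of $e_1$. Lemma~\ref{lem:nilpotent}(2) now gives $\mf a(L'S)^n \subseteq I \subseteq \mf aS$ for some $n$. Uniqueness holds because $\mf ae_1^n \subseteq \mf a'S$ implies $\mf a \subseteq \mf a'$.

If $I$ strictly contains $\mf z_\lambda S$, then $\mf a = Z$. So $S/I$ is, modulo a nilpotent ideal, a quotient of $S(\mf k/L')$; being commutative, it has GK-dimension at most $\dim \mf k/L'$. If also $\lambda \neq 0$, then some element of $\mf c$ is both nilpotent and invertible in $S/I$, so $I = S$. Finally, any nonzero $I$ contains $\mf a\mf c^n$, which is nonzero if $\mf c \neq 0$.
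\end{proof}

\section{Primitive ideals in affine type}\label{AFFINE}

In this section $A$ is affine, so $\mf c = \kk c$. By \cite[Theorems~7.4 and 8.3]{Kac},
\[ \mc L := L'/\mf c \cong \mf g[t,t^{-1}]^\sigma\]
for a finite-dimensional simple Lie algebra $\mf g$ and an automorphism $\sigma$ of finite order $r$. Put $z = t^r$ and $O = \kk[z,z^{-1}]$. Then $\mc L$ is a Lie algebra over $O$, free of finite rank. We will use that $U(\mc L)$ has just-infinite growth \cite[Theorem~1.1(0)]{BS}.

The tensor power $\mc L^{\otimes n}$, taken over $\kk$, is a module over $O_n = O^{\otimes n} = \kk[z_1^{\pm1},\dots,z_n^{\pm1}]$. Let $\pi: \mc L^{\otimes n} \to U(\mc L)$ be multiplication. For untwisted $\mc L$, the next proposition follows from \cite[Theorem~1.1]{PS}, which allows $\phi$ to be a Vandermonde determinant. We need only some nonzero $\phi$, and this has a short proof in all types. The use of symmetric Laurent polynomials in its first step is taken from \cite{PS}.

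\begin{proposition}\label{prop:identity}
Let $J$ be a nonzero proper ideal of $U(\mc L)$. There are $n \geq 1$ and $0 \neq \phi \in O_n$ with $\pi(\phi\,\mc L^{\otimes n}) \subseteq J$.
\end{proposition}
\begin{proof}
Let $X$ be the set of nonzero $x \in \mc L$ for which some $h \in \mc L$ satisfies $[h,x] = x$. Fix such $x$ and $h$. The subalgebra $Ox$ is abelian and infinite-dimensional, so $U(Ox) = S(Ox)$ has infinite GK-dimension. Hence $J \cap S(Ox) \neq 0$. This intersection is stable under $\ad h$, so $J \cap S^m(Ox) \neq 0$ for some $m \geq 1$.

The map $\psi \mapsto \pi(\psi x^{\otimes m})$ identifies the symmetric elements of $O_m$ with $S^m(Ox)$. Under this identification, $\ad(z^jh)$ is multiplication by $z_1^j + \dots + z_m^j$. These power sums, for $j \in \ZZ$, generate the ring of symmetric Laurent polynomials. So $J \cap S^m(Ox)$ corresponds to a nonzero ideal of that ring; let $\psi$ be a nonzero element of it. Symmetrising $\psi' \in O_m$ does not change $\pi(\psi\psi' x^{\otimes m})$, and so $\pi(\psi O_m x^{\otimes m}) \subseteq J$.

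The set $X$ contains the $e_i$ and $f_i$, and is stable under all automorphisms of $\mc L$. These include $\exp(\epsilon \ad e_i)$ and $\exp(\epsilon\ad f_i)$ for $\epsilon \in \kk$, so the span of $X$ is stable under $\ad e_i$ and $\ad f_i$, and equals $\mc L$. Choose $x_1,\dots,x_p \in X$ that generate $\mc L$ as an $O$-module, with corresponding $m_i$ and $\psi_i$. Put $n = m_1 + \dots + m_p$ and
\[ \phi = \prod_{j<j'}(z_j - z_{j'}) \cdot \prod_{i=1}^p\ \prod_{1 \leq j_1<\dots<j_{m_i} \leq n}\psi_i(z_{j_1},\dots,z_{j_{m_i}}) \in O_n.\]

As $\phi$ is alternating, $\phi\,\mc L^{\otimes n}$ is stable under permutations of the tensor factors. The restriction of $\pi$ to this space is invariant under them. Indeed, interchanging factors $j$ and $j+1$ changes $\pi$ by the result of bracketing those factors, and this vanishes on $(z_j - z_{j+1})\mc L^{\otimes n}$ because the bracket is $O$-bilinear.

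The $O_n$-module $\mc L^{\otimes n}$ is generated by the tensors $y = x_{i_1}\otimes\dots\otimes x_{i_n}$. In each of these, some $x_i$ occurs at least $m_i$ times. Moving $m_i$ such factors to the front shows that
\[ \pi(\phi O_n y) \subseteq \pi(\psi_iO_{m_i}x_i^{\otimes m_i})\,U(\mc L) \subseteq J. \qedhere\]
\end{proof}

We now turn this into a linear relation on a simple module. The linear independence argument is a classical one from the theory of generalised polynomial identities \cite{Amitsur, Martindale}. We also use Quillen's lemma \cite{Quillen}: if a filtered $\kk$-algebra has commutative and finitely generated associated graded ring, then every endomorphism of a simple module is algebraic over $\kk$.

\begin{theorem}\label{thm:primitive}
Let $N$ be a simple $\mc L$-module whose annihilator $J$ in $U(\mc L)$ is nonzero. Then $f(z)\mc L \subseteq J$ for some nonzero $f \in \kk[z]$.
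\end{theorem}
\begin{proof}
Take $\phi = \sum_{\mathbf j} c_{\mathbf j}z_1^{j_1}\cdots z_n^{j_n}$ from Proposition~\ref{prop:identity}, and put $v_j = z^je_1 \in \mc L$. For $x,y \in \mc L$ we have $y\,(z^jx) = (z^jx)\,y + z^j[y,x]$ in $U(\mc L)$. By induction, for $u \in U(\mc L)$ we can write $u\,(z^jx) = \sum_i (z^jx'_i)\,u'_i$, where $x'_i \in \mc L$ and $u'_i \in U(\mc L)$ do not depend on $j$. Using this to move the elements $u_i$ below to the right, we obtain
\begin{equation}\label{eq:GPI}
\sum_{\mathbf j}c_{\mathbf j}\,v_{j_1}u_1v_{j_2}u_2\cdots v_{j_n}u_n \in \pi(\phi\,\mc L^{\otimes n})U(\mc L) \subseteq J \qquad\text{for all } u_1,\dots,u_n \in U(\mc L).
\end{equation}

Let $D = \End_{\mc L}(N)$, a division algebra, and let $K$ be its centre. We claim that the operators $v_j$ on $N$ are linearly dependent over $K$. Suppose not. For a finite set $B \subset \ZZ$, consider the tuples $(m_j) \in N^B$ such that
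\[ \sum_{j \in B}v_j\,u\,m_j = 0 \quad\text{for all } u \in U(\mc L).\]
They form a submodule of $N^B$ over $U(\mc L)\otimes D$. Over this ring $N$ is simple, with endomorphism ring $K$. If the submodule were nonzero, it would contain $\{(\kappa_jm)_j : m \in N\}$ for some $\kappa_j \in K$, not all zero. Taking $u = 1$ would give $\sum\kappa_jv_j = 0$ on $N$. So the submodule is zero.

Now apply \eqref{eq:GPI} to a nonzero $m \in N$. Using the previous paragraph $n$ times, to remove $v_{j_1}u_1$, then $v_{j_2}u_2$, and so on, we find $c_{\mathbf j}m = 0$ for all $\mathbf j$. This contradicts $\phi \neq 0$ and proves the claim.

So $\sum_j \kappa_j (z^je_1)$ acts as zero, for some $\kappa_j \in K$ that are not all zero. The $y \in \mc L$ for which $\sum_j\kappa_j(z^jy)$ acts as zero form a Lie ideal containing $e_1$, which is $\mc L$ by (F5). After shifting indices and rescaling,
\[ \sum_{j=0}^q\kappa_j(z^jy) = 0 \text{ on $N$ for all } y \in \mc L, \qquad\text{with } \kappa_q = 1,\ \kappa_0 \neq 0.\]
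Put $K_0 = \kk[\kappa_0^{\pm1},\kappa_1,\dots,\kappa_q] \subseteq K$. This relation shows that the image of $\mc L$ in $\End_\kk(N)$ spans a finitely generated $K_0$-module. Filter the algebra generated by $K_0$ and this image by placing $K_0$ in degree $0$ and $\mc L$ in degree $1$. The associated graded ring is commutative and finitely generated over $\kk$, and $N$ is a simple module on which the $\kappa_j$ act as endomorphisms. By Quillen's lemma they are algebraic over $\kk$, and so lie in $\kk$. Take $f = \sum_j \kappa_jz^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:U}(3) in affine type]
Let $J$ be a primitive ideal of $U(L')$, so that $J \cap \kk[c]$ is prime. If this intersection is zero, then $J = 0$ by \cite[Theorem~1.1(2)]{BS}. If it is $(c-\lambda)$ with $\lambda \neq 0$, then $J = (c-\lambda)U(L')$ by \cite[Theorem~1.1(1)]{BS}. Otherwise $c \in J$. Then either $J = cU(L')$, or by Theorem~\ref{thm:primitive} the ideal $J$ contains the preimage in $L'$ of some $f(z)\mc L$ with $f \neq 0$. This preimage has finite codimension.
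\end{proof}

\section{The ascending chain condition}\label{ACC}

We finish by allowing $A$ to be any generalised Cartan matrix. Then $U(\mf k)$ is the tensor product of the corresponding algebras $U(\mf k_j)$ for the components of $A$.

\begin{proof}[Proof of Proposition~\ref{iprop:ACC}]
Suppose no component is affine. The components of finite type together contribute a noetherian algebra. By induction, it is enough to show that if $R$ has ACC on ideals and $\mf k$ is indecomposable of indefinite type, then $R\otimes U(\mf k)$ has ACC on ideals. The usual leading coefficient argument shows that this ACC passes from $R$ to polynomial rings over $R$ in finitely many central variables.

Let $J_1 \subseteq J_2 \subseteq \cdots$ be ideals of $R \otimes U(\mf k)$. The ideals of $R\otimes Z$ attached to them by Theorem~\ref{thm:sandwich} form an ascending chain, so we may assume that they all equal $\mf a$. By \eqref{eq:layer}, the $J_i/\mf a\mf m$ then form a chain of sub-bimodules in a subquotient of the ring $R\otimes Z\otimes S(\mf k/L')$. This is a polynomial ring over $R$, so the chain stops.

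For the converse, it is enough to show that $U_0(L')$ and $U_0(L)$ fail ACC when $A$ is affine. The following is the example of \cite[Section~3.2]{PS}, adapted to allow a twist and the derivation. In the notation of Section~\ref{AFFINE}, map $U_0(L') = U(\mc L)$ to $U(\mf g)[t,t^{-1}]$, and let $B$ be the image of the augmentation ideal. Then $OB = B$ and $O \cap B = 0$. The Casimir element $\Omega$ of $\mf g$ lies in $B$, as one sees from dual bases of $\mf g$ consisting of $\sigma$-eigenvectors. Since $\Omega$ is central and is not a zero divisor, the spaces
\[ \Omega\,(\kk + \kk z + \dots + \kk z^n + B), \qquad n \geq 0,\]
form a strictly ascending chain of ideals of the image $\kk + B$. Let $I_n \subset U_0(L')$ be their preimages. These are graded by degree in $t$, so they are stable under the degree derivation $d \in L$. As $U_0(L) = \bigoplus_j U_0(L')d^j$, the spaces $\bigoplus_j I_nd^j$ form a strictly ascending chain of ideals of $U_0(L)$.
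\end{proof}

\end{document}
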